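# A Bertini theorem for the monodromy of convergent and overconvergent $F$-isocrystals

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Extensions of negative slope along arcs
2. The case of a constant Newton polygon
3. Restriction to a general curve

**Résumé**

La restriction à une courbe section linéaire générale ne change pas la catégorie tannakienne engendrée par un $F$-isocristal convergent, surconvergent ou partiellement surconvergent.

**Abstract**

Let $k$ be a perfect field of characteristic $p>0$. Let $Y\subset\mathbb P^N_k$ be a quasi-projective variety, $X\subset Y$ a smooth geometrically connected dense open subset, and $\mathcal M$ an $F$-isocrystal on $X$, overconvergent along $Y\setminus X$. We show that the curve sections by linear spaces in a dense Zariski open subset of the Grassmannian preserve the Tannakian category generated by $\mathcal M$. The case $Y=X$ is a Lefschetz theorem for arbitrary convergent $F$-isocrystals. No condition is imposed on the ramification or on the singularities of $Y$. Over a finite field we also obtain such a curve defined over the ground field. The statement is false without Frobenius structure.

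Keywords: convergent $F$-isocrystals, overconvergent $F$-isocrystals, monodromy groups, Bertini and Lefschetz theorems.

## Introduction

The monodromy of a lisse $\ell$-adic sheaf can be read on a well chosen curve. This article proves the corresponding statement for $F$-isocrystals, including those which are only convergent.

For overconvergent $F$-isocrystals, Kedlaya conjectured that an irreducible object stays irreducible on some curve [K 3, conj 5.19]. Abe and Esnault proved a Lefschetz theorem of this kind over finite fields [A-E]. D'Addezio obtained a Tannakian form under a tameness hypothesis at the boundary [D]. Their methods use logarithmic extensions to a compactification, which a convergent $F$-isocrystal need not admit, even after an alteration. To our knowledge the convergent case was open. So was the question whether a general *linear* section suffices for a wildly ramified overconvergent object.

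In §1 we study extensions of the unit object by an isoclinic object of negative slope. The fixed point equation for Frobenius bounds the denominators of any splitting [lemma (1.2)]. It follows that non-splitting is detected by a finite jet of a curve, and is a Zariski open condition on that jet [prop (1.4)]. That formal neighbourhoods see such extensions is related to the local monodromy theorem of D'Addezio and van Hoften [D-vH], which we do not use.

In §2 we treat a constant Newton polygon [prop (2.2)]. The graded pieces of the slope filtration are controlled by Serre's Frattini argument [S, 10.6], and the extensions between them by §1.

In §3 we recognise the subobjects that extend to $(X,Y)$ by the inertia of their determinant [lemma (3.3)]. Passing through rank one objects and full faithfulness is a device also found in [A-D] and [D]. The Bertini theorem follows [theo (3.4)], together with its variant over finite fields [theo (3.5)].

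## 1. Extensions of negative slope along arcs

**1.0.** Let $k$ be a perfect field of characteristic $p$, $W=W(k)$ and $K=W[1/p]$. A *pair* $(X,Y)$ is a $k$-variety $Y$ with a smooth dense open subset $X$. We write $F\text{-Isoc}(X,Y)$ for the category of $F$-isocrystals on $X$ overconvergent along $Y\setminus X$. The convergent category is $F\text{-Isoc}(X)=F\text{-Isoc}(X,X)$. For $Y$ proper one gets the overconvergent category.

We denote by $\langle\mathcal M\rangle$ the full subcategory generated by $\mathcal M$ under sums, tensor products, duals and subquotients. Inverse images are exact and preserve ranks. Hence, for $X$ connected, two subobjects which agree on a nonempty pair over $(X,Y)$ are equal.

We use the following results.

- **(1.0.1)** Unit-root convergent $F$-isocrystals on a connected $X$ are equivalent to $\mathbb Q_p$-local systems. If $k\supset\mathbb F_q$, $q=p^r$, the same holds for $F^r$-isocrystals and $\mathbb Q_q$-local systems [Cr], [K 3, theo 3.7].
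- **(1.0.2)** The Newton polygon of a convergent $F$-isocrystal is constant on a dense open subset. There the object has a filtration by subobjects with isoclinic quotients of increasing slopes [K 3, theo 3.12, cor 4.2].
- **(1.0.3)** The functor $F\text{-Isoc}(X,Y)\to F\text{-Isoc}(X)$ is fully faithful [K 2, theo 4.2.1], [K 3, theo 5.3].
- **(1.0.4)** Let $U\subset X$ be open and dense, and $\mathcal N\in F\text{-Isoc}(X,Y)$. Every subobject of $\mathcal N|_{(U,Y)}$ comes from a subobject of $\mathcal N$ [K 1, prop 5.3.1].
- **(1.0.5)** Let $(C,D)$ be a pair with $D$ a smooth curve. The local system attached to a unit-root object of $F\text{-Isoc}(C,D)$ has finite inertia at each point of $D$ [T 1].
- **(1.0.6)** Let $\pi:(U,Y)\to(U_0,Y_0)$ be finite, with $U=\pi^{-1}(U_0)$ étale over $U_0$. Then $\pi^*$ has a right adjoint $\pi_*$, compatible with the finite étale direct image of convergent $F$-isocrystals [T 2, 5.1], [K 1, 2.6].

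**1.1.** In §1 and §2 the field $k$ is algebraically closed. Let $V=\operatorname{Spec}R$ be smooth and connected of dimension $d\ge2$, locally closed in $\mathbb P^N$, and admitting étale coordinates. Fix $q=p^r$. Choose a $p$-adically complete smooth lift $A$ of $R$, with étale coordinates $z_1,\dots,z_d$ and a lift $\sigma$ of the $q$-th power map.

Let $\mathbb L$ be a torsion free $\mathbb Z_q$-local system on $V$. It defines a finite projective $A$-module $M$ with a connection $\nabla$ and a unit-root Frobenius $\Phi_0$. Fix an integer $a\ge1$, and let $\mathcal A$ be the $F^r$-isocrystal $(M[1/p],\nabla,\Phi=p^{-a}\Phi_0)$. Consider an extension of convergent $F^r$-isocrystals
$$0\to\mathcal A\to\mathcal E\to\mathbf 1\to0 .$$
Its module is $E=M[1/p]\oplus A[1/p]e$, where $e$ lifts $1$. After replacing $\mathbb L$ by $p^{-c}\mathbb L$ for some $c$, we have
$$\eta:=\nabla e\in M\otimes\Omega^1_A,\qquad b:=\Phi e-e\in M .$$
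The form $\eta$ is closed. If $\mathbb L''$ is a torsion free quotient of $\mathbb L$, we write $M'',\mathcal E'',\eta''$ for the objects obtained by pushout.

Let $B$ be a $p$-adically complete ring without $p$-torsion. Let $\gamma,\gamma':A\to B$ be homomorphisms which agree on $W$ and modulo $p$. The Taylor isomorphism $\epsilon:\gamma'^*E\to\gamma^*E$ satisfies
$$\epsilon(e)-e=\sum_{\alpha\ne0}\frac{(\gamma'z-\gamma z)^\alpha}{\alpha!}\,\nabla^\alpha e\ \in\ \gamma^*M. \tag{1.1.1}$$
Indeed the series converges because $\mathcal E$ is convergent, the ideal $pB$ has divided powers, and $\nabla^\alpha e\in M$ for $\alpha\neq0$.

An *arc* is a $k$-homomorphism $R\to k[[t]]$. Lift it to $\gamma:A\to W[[t]]$. The local system becomes constant on the arc, and we denote its fibre again by $\mathbb L''$. Then $\gamma^*M''=\mathbb L''\otimes W[[t]]$ with the trivial connection, tensor products being over $\mathbb Z_q$. Write
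$$\gamma^*\eta''=\sum_{j\ge1}c_j\,t^{j-1}dt .$$
By (1.1.1), another lift changes this form by the differential of an element of $\mathbb L''\otimes W[[t]]$. So the classes
$$\bar c_j\in(\mathbb L''\otimes W)/j \tag{1.1.2}$$
depend only on the arc. They all vanish if and only if $\gamma^*\eta''$ has a primitive in $\mathbb L''\otimes W[[t]]$.

**Lemma (1.2).** *Suppose that $\mathcal E''$ splits on a smooth curve $C\subset V$. Then all the $\bar c_j$ vanish for every arc factoring through $C$.*

*Proof.* We may take $\mathbb L''=\mathbb L$ and $C$ affine and connected. Choose a lift $B$ of $C$, a Frobenius lift $\sigma_B$, and a lift $\gamma:A\to B$ of the restriction map. Put $M_B=\gamma^*M$. By (1.1.1) applied to $\sigma_B\gamma$ and $\gamma\sigma$, the Frobenius of $\gamma^*E$ satisfies $\Phi e-e\in p^{-a}M_B$.

A splitting is a horizontal element $e+f$ fixed by $\Phi$, with $f\in M_B[1/p]$. Thus
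$$p^{-a}\Phi_0f-f\in p^{-a}M_B .$$
As $B/p$ is reduced, $\Phi_0$ is injective on $M_B/p$, and so preserves the $p$-adic valuation $v$. The left side therefore has valuation $v(f)-a$. Hence $f\in M_B$. Since $\gamma^*\eta=-\nabla f$, the lemma follows. $\square$

**Lemma (1.3).** *Let $x\in V(k)$, and let $\hat A=W[[x_1,\dots,x_d]]$ be the completion of $A$ at $x$. Let $g\in\mathbb L''\otimes K[[x_1,\dots,x_d]]$ be the primitive of $\eta''$ without constant term. If $g\in\mathbb L''\otimes\hat A$, then $\mathcal E''$ splits on $V$.*

*Proof.* Take $\mathbb L''=\mathbb L$. The element $e-g$ of $E\otimes\hat A$ is horizontal. So $(\Phi-1)(e-g)$ is a horizontal element of $\mathbb L\otimes\hat A[1/p]$, that is, an element of $\mathbb L\otimes K$. On this space $\Phi-1$ is bijective, with inverse $\sum_{n\ge1}\Phi^{-n}$. After adding a constant to $e-g$, we obtain a horizontal element $e+f$ fixed by $\Phi$, with $f\in M\otimes\hat A[1/p]$. It satisfies
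$$\Phi_0f=p^a(f-b). \tag{1.3.1}$$

It remains to show that $f\in M[1/p]$. Put $N=M\otimes_A(\hat A/A)$ and $\hat R=\hat A/p$. The map $R\to\hat R$ is injective and $A$ is complete, so $N$ is $p$-torsion free and $p$-adically separated.

The ring $R$ is normal, and $\operatorname{Frac}\hat R$ is separable over $\operatorname{Frac}R$. Hence an element of $\hat R$ whose $q$-th power lies in $R$ belongs to $R$. Since $M$ is projective and the linearisation of $\Phi_0$ is bijective, $\Phi_0$ is injective on $N/p$. It therefore preserves the valuation on $N[1/p]$.

By (1.3.1) the image $\bar f$ of $f$ in $N[1/p]$ satisfies $\Phi_0\bar f=p^a\bar f$. Thus $\bar f=0$, and $e+f\in E$ is a splitting. $\square$

Let $\mathrm{Gr}$ be the Grassmannian of linear subspaces of codimension $d-1$ in $\mathbb P^N$. Let $J$ be the variety of pairs $(x,\Lambda)\in V\times\mathrm{Gr}$ such that $\Lambda$ meets $V$ transversally at $x$. It is open in a Grassmann bundle over $V$, hence irreducible, and it dominates $\mathrm{Gr}$. A smooth curve $C\subset V$ has *contact of order $m$* with $(x,\Lambda)$ if it contains the subscheme of length $m+1$ of $V\cap\Lambda$ supported at $x$.

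**Proposition (1.4).** *Suppose that $\mathcal E''$ is nonsplit for every nonzero torsion free quotient $\mathbb L''$ of $\mathbb L$. Then there are a dense open subset $J_0\subset J$ and an integer $m$ with the following property. If a smooth curve $C\subset V$ has contact of order $m$ with a point of $J_0(k)$, then none of these $\mathcal E''$ splits on $C$.*

*Proof.* First fix $\mathbb L''$. Choose $x\in V(k)$ and linear forms $\ell_0,\dots,\ell_d$ such that the $\ell_i/\ell_0$, $i\geq1$, are a regular system of parameters at $x$. Lift them to coordinates $x_i$ of $\hat A$.

By (1.3), some homogeneous component $g_j$ of $g$ is not integral. As $k$ is infinite, there is $y\in k^d$ with $y_1\ne0$ such that the value $g_j([y_1],\dots,[y_d])$ at the Teichmüller representatives is not integral. By homogeneity we may take $y_1=1$.

Let $\Lambda$ be defined by $\ell_i=y_i\ell_1$ for $2\le i\le d$. The map $x_i\mapsto[y_i]t$ lifts the arc of $V\cap\Lambda$ at $x$. For this lift $c_j=j\,g_j([y])$. Hence $\bar c_j\ne0$. Let $p^n$ be the exact power of $p$ dividing $j$.

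We show that this persists near $(x,\Lambda)$. On an affine neighbourhood $J'$ of this point, the function
$$t=\ell_1/\ell_0-(\ell_1/\ell_0)(x')$$
is a uniformiser of $V\cap\Lambda'$ at $x'$, for all $(x',\Lambda')\in J'$. This gives a universal arc $R\to\mathcal O(J')[[t]]$.

Take a finite étale cover of $J'$ which trivialises the inverse image of $\mathbb L/p^n$, and let $S$ be the perfection of its coordinate ring. Lift the universal arc to $A\to W(S)[[t]]$. The coefficient of $t^{j-1}dt$ in the inverse image of $\eta''$ modulo $p^n$ is an element of $\mathbb L''\otimes W_n(S)$. Its value at a $k$-point is the class $\bar c_j$ of the corresponding arc. Its nonvanishing locus is open. So $\bar c_j\ne0$ on a nonempty open subset $J(\mathbb L'')$ of $J$.

The class $\bar c_j$ depends on $\mathbb L''$ only through the quotient $\mathbb L''/p^n$ of $\mathbb L/p^n$. The nonzero torsion free quotients of $\mathbb L$ form a closed subset of the $\mathbb Z_q$-points of a finite union of Grassmannians, hence a compact set. Finitely many pairs $(j,J(\mathbb L''))$ therefore serve for all $\mathbb L''$. Let $J_0$ be the intersection of these open sets, and $m$ the largest of these $j$.

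Finally, $\bar c_j$ depends only on the arc modulo $t^{j+1}$, because two arcs congruent modulo $t^{j+1}$ have lifts congruent modulo $t^{j+1}$. We conclude by (1.2). $\square$

## 2. The case of a constant Newton polygon

**2.1.** Keep $V$ as in (1.1), and let $\mathcal M\in F\text{-Isoc}(V)$ have constant Newton polygon. Choose $r$ such that the slopes of $\mathcal M$, viewed as an $F^r$-isocrystal, are integers.

By (1.0.1) and (1.0.2), the graded object $\operatorname{gr}\mathcal M$ corresponds to a $\mathbb Z$-graded $\mathbb Q_q$-local system. Let $\Pi$ be the image of $\pi_1(V)$ in the automorphism group of a fibre. This is a compact $p$-adic Lie group, so its Frattini subgroup $\operatorname{Fr}(\Pi)$ is open [S, 10.6]. A closed subgroup of $\Pi$ which surjects onto the finite group $\Pi/\operatorname{Fr}(\Pi)$ is equal to $\Pi$.

**Proposition (2.2).** *There are a dense open subset $J_0\subset J$ and an integer $m$ with the following property. Let $C\subset V$ be a smooth connected curve such that:*

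*(a) $\pi_1(C)\to\Pi/\operatorname{Fr}(\Pi)$ is surjective;*

*(b) $C$ has contact of order $m$ with a point of $J_0(k)$.*

*Then, for every $\mathcal N\in\langle\mathcal M\rangle$, every subobject of $\mathcal N|_C$ comes from a subobject of $\mathcal N$.*

*Proof.* It suffices to work with $F^r$-isocrystals. Indeed, an $F^r$-subobject of $\mathcal N$ whose restriction to $C$ is stable under $F$ is itself stable under $F$, by (1.0).

For $x\in V(k)$, the Dieudonné–Manin theorem gives a fibre functor over $\mathbb Q_q$,
$$\omega_x(\mathcal N)=\bigoplus_{i\in\mathbb Z}\mathcal N_x^{\Phi=p^i}.$$
It is also the fibre at $x$ of the graded local system of $\operatorname{gr}\mathcal N$. Étale paths thus identify the various $\omega_x$, with their gradings. The objects constructed below are therefore independent of $x$.

Let $P$ and $L$ be the Tannaka groups of $\mathcal M$ and $\operatorname{gr}\mathcal M$. Let $\nu:\mathbb G_m\to P$ be the cocharacter of the grading. The group $L$ is the Zariski closure of $\Pi\cdot\nu(\mathbb G_m)$, and $\nu$ is central in $L$. The kernel $U$ of the surjection $P\to L$ acts trivially on $\operatorname{gr}\mathcal M$. Hence $U$ is unipotent, and $\nu$ has strictly negative weights on its Lie algebra $\mathfrak u$. As representations of $L$ we have
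$$\mathfrak u/[\mathfrak u,\mathfrak u]=\bigoplus_{a\ge1}\mathfrak a_a,$$
where $\mathfrak a_a$ has weight $-a$.

The subspace $\mathbb Q_q\,d\nu+\mathfrak u$ of $\operatorname{Lie}P$ is stable under $P$. Pushing out along $\mathfrak u\to\mathfrak a_a$ gives extensions of representations of $P$,
$$0\to\mathfrak a_a\to\mathfrak e_a\to\mathbb Q_q\to0 .$$
They correspond to extensions $\mathcal E_a$ of $\mathbf 1$ by isoclinic objects of slope $-a$, as in (1.1).

These extensions satisfy the hypothesis of (1.4). Let $\mathfrak a'\subsetneq\mathfrak a_a$ be a subrepresentation. A $P$-invariant lift of $1$ to $\mathfrak e_a/\mathfrak a'$ has weight zero, so it can only be the class of $d\nu$. This class is not invariant, because $[\mathfrak u,d\nu]=\mathfrak u$ surjects onto $\mathfrak a_a/\mathfrak a'$. Choose $J_0$ and $m$ which serve in (1.4) for the finitely many $\mathcal E_a$ with $\mathfrak a_a\neq0$.

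Let $C$ satisfy (a) and (b), and take $x\in C(k)$. The Tannaka group $P_C$ of $\mathcal M|_C$ is a closed subgroup of $P$ containing $\nu$. By (a) it surjects onto $L$. Put $\mathfrak u_C=\mathfrak u\cap\operatorname{Lie}P_C$. Its image in $\mathfrak u/[\mathfrak u,\mathfrak u]$ is stable under $L$, so has the form $\bigoplus\mathfrak a'_a$.

For $h\in P_C$ we have $\operatorname{Ad}(h)d\nu-d\nu\in\mathfrak u_C$. Thus $\mathfrak e_a/\mathfrak a'_a$ splits as a representation of $P_C$. By (b) and (1.4), this forces $\mathfrak a'_a=\mathfrak a_a$ for every $a$. As $\mathfrak u$ is nilpotent, $\mathfrak u_C=\mathfrak u$. Hence $P_C=P$, which proves the proposition. $\square$

**Remark (2.3).** A rank one object of $\langle\mathcal M\rangle$ becomes unit-root after multiplying its Frobenius by a power of $p$. The resulting character of $\pi_1(V)$ factors through $\Pi$, since $U$ has no nontrivial character.

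## 3. Restriction to a general curve

**3.1.** The field $k$ is again only assumed perfect. Let $(X,Y)$ be a pair, with $Y$ quasi-projective and $X$ geometrically connected of dimension $d\ge2$. Let $\mathcal M\in F\text{-Isoc}(X,Y)$, and let $\tilde Y$ be the normalisation of $Y$.

Choose a dense affine open subset $V\subset X$, with étale coordinates, on which the Newton polygon is constant. Fix a projective embedding of $V$. Applying §2 to the convergent $F$-isocrystal $\mathcal M|_{V_{\bar k}}$ gives $\Pi$, $J_0$ and $m$.

Let $I\subset\Pi^{\mathrm{ab}}$ be the subgroup generated by the inertia groups at the finitely many codimension one points of $\tilde Y_{\bar k}$ outside $V_{\bar k}$. It is closed. Choose an open subgroup $\Pi'\subset\Pi^{\mathrm{ab}}$ with $\Pi'\cap I\subset\operatorname{Fr}(I)$, and put $\Gamma=\Pi^{\mathrm{ab}}/\Pi'$.

For a smooth curve $C\subset X$, we denote by $D$ its closure in $Y$ and by $\tilde D$ the normalisation of $D$. There is a canonical map $\tilde D\to\tilde Y$.

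**Proposition (3.2).** *Let $C\subset X$ be a smooth geometrically connected curve. Suppose that, over $\bar k$, the curve $C\cap V$ satisfies (a) and (b) of (2.2), and that:*

*(c) $\tilde D$ maps into the smooth locus of $\tilde Y$, and every character of $\Gamma$ which is ramified at a codimension one point of $\tilde Y$ is ramified at a point of $\tilde D$.*

*Then the restriction functor $\langle\mathcal M\rangle\to\langle\mathcal M|_{(C,D)}\rangle$ is an equivalence.*

This will follow from the next lemma.

**Lemma (3.3).** *Let $\mathcal N\in F\text{-Isoc}(X,Y)$, and let $\mathcal T$ be a subobject of $\mathcal N|_V$ in $F\text{-Isoc}(V)$. Let $\chi$ be the character of the unit-root twist of $\det\mathcal T$. If $\chi$ has finite inertia at every codimension one point of $\tilde Y$, then $\mathcal T$ comes from a subobject of $\mathcal N$.*

*Proof of (3.3).* Let $h$ be the rank of $\mathcal T$. We may assume $h\geq1$.

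Suppose first that $Y$ is smooth and $X=V$. Some power $\chi^n$ is unramified in codimension one. By Zariski–Nagata purity it is a character of $\pi_1(Y)$. So $(\det\mathcal T)^{\otimes n}$ extends to a convergent $F$-isocrystal on $Y$, and in particular to an object $\mathcal L$ of $F\text{-Isoc}(X,Y)$.

By (1.0.3) the inclusion $\mathcal L\to(\bigwedge^h\mathcal N)^{\otimes n}$ is defined on $(X,Y)$. Exterior multiplication on the first factor gives a morphism
$$\mathcal N\longrightarrow\mathcal L^\vee\otimes\textstyle\bigwedge^{h+1}\mathcal N\otimes(\bigwedge^h\mathcal N)^{\otimes(n-1)} .$$
Its kernel restricts to $\mathcal T$.

In general the required subobject is unique, so the question is local on $Y$ and we may assume $Y$ affine. Noether normalisation gives a finite, generically étale map $\pi:Y\to\mathbb A^d$. Choose a dense open subset $U_0\subset\mathbb A^d$ such that $U=\pi^{-1}(U_0)$ lies in $V$ and is étale over $U_0$. By (1.0.6) we have $\pi_*\mathcal N\in F\text{-Isoc}(U_0,\mathbb A^d)$, with a convergent subobject $\pi_*\mathcal T$.

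The character of $\det\pi_*\mathcal T$ is $\det(\operatorname{Ind}\chi)$, up to a character of order at most two. The points of $\tilde Y$ above a codimension one point of $\mathbb A^d$ have codimension one. Hence $\operatorname{Ind}\chi$ has finite inertia in codimension one. By the first case, $\pi_*\mathcal T$ comes from a subobject $\mathcal T_0$ of $\pi_*\mathcal N$.

The image of $\pi^*\mathcal T_0\to\mathcal N|_{(U,Y)}$ restricts to $\mathcal T|_U$. It extends to $(X,Y)$ by (1.0.4). $\square$

*Proof of (3.2).* Let $\mathcal N\in\langle\mathcal M\rangle$, and let $\mathcal S$ be a subobject of $\mathcal N|_{(C,D)}$. It suffices to show that $\mathcal S$ comes from a subobject of $\mathcal N$. Applied to graphs of morphisms, this gives full faithfulness. It also shows that the essential image is stable under subquotients.

By (2.2) there is a subobject $\bar{\mathcal T}$ of $\mathcal N|_{V_{\bar k}}$ which restricts to $\mathcal S$ on $(C\cap V)_{\bar k}$. It is unique, hence stable under $\operatorname{Gal}(\bar k/k)$.

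It descends to $V$, as follows. Choose a lattice $N_0$ in the module of $\mathcal N$ over a lift of $V$. Let $\bar T_0$ be the intersection of the module of $\bar{\mathcal T}$ with $N_0\hat\otimes W(\bar k)$. Then $\bar T_0/p^n$ is a Galois stable submodule of $N_0\otimes W_n(\bar k)$, so it descends to a submodule of $N_0/p^n$. Pass to the limit and invert $p$. The resulting submodule is stable under the connection and Frobenius, since this holds after extension of scalars. We obtain $\mathcal T\subset\mathcal N|_V$ restricting to $\mathcal S$ on $C\cap V$.

Let $I_C\subset\Pi^{\mathrm{ab}}$ be generated by the inertia groups at the finitely many points of $\tilde D_{\bar k}$ outside $V_{\bar k}$. By purity, the cover with group $\Pi^{\mathrm{ab}}/I$ is étale over the smooth locus of $\tilde Y_{\bar k}$. The first part of (c) thus gives $I_C\subset I$. The second part shows that $I_C$ and $I$ have the same image in $\Gamma$. Hence $I=I_C\cdot\operatorname{Fr}(I)$, and $I=I_C$.

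Let $\chi$ be the character of $\det\mathcal T$. By (2.3), its restriction to $\pi_1(V_{\bar k})$ factors through $\Pi^{\mathrm{ab}}$. On $C\cap V$ it is the character of $\det\mathcal S$, so $\chi(I_C)$ is finite by (1.0.5). Thus $\chi(I)$ is finite.

By (3.3), $\mathcal T$ comes from a subobject of $\mathcal N$. The restriction of this subobject to $(C,D)$ agrees with $\mathcal S$ on $C\cap V$, hence is equal to $\mathcal S$. $\square$

**Theorem (3.4).** *Let $k$ be a perfect field of characteristic $p>0$. Let $(X,Y)$ be a pair, with $Y$ locally closed in $\mathbb P^N_k$ and $X$ geometrically connected of dimension $d\ge2$. Let $\mathcal M\in F\text{-Isoc}(X,Y)$.*

*There is a dense open subset $\mathcal U$ of the Grassmannian of linear subspaces of codimension $d-1$ with the following property. For every $\Lambda\in\mathcal U(k)$, the curve $C=X\cap\Lambda$ is smooth and geometrically connected, and restriction is an equivalence*
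$$\langle\mathcal M\rangle\ \xrightarrow{\ \sim\ }\ \langle\mathcal M|_{(C,D)}\rangle,$$
*where $D$ is the closure of $C$ in $Y$.*

*Proof.* We check over $\bar k$ that a general $\Lambda$ satisfies the hypotheses of (3.2). The intersection of the finitely many conjugates of the resulting open set is then defined over $k$.

By Bertini's theorems [J, I, 6.11], a general section is smooth and connected, and has irreducible inverse image in the cover of $V$ with group $\Pi/\operatorname{Fr}(\Pi)$. This gives (a). Condition (b) holds because $J_0$ dominates $\mathrm{Gr}$. The singular locus of $\tilde Y$ has dimension at most $d-2$, so a general $\Lambda$ misses its image. The rest of (c) results from the following assertion, applied to the finitely many characters of $\Gamma$.

**(3.4.1)** *Let $V'\to V$ be a finite étale Galois cover, ramified along a prime divisor $Z$ of $\tilde Y$. For general $\Lambda$, the curve $\tilde D$ has points above $Z$, and the cover is ramified at each of them.*

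Let $\mathcal W\subset\tilde Y\times\mathrm{Gr}$ be the incidence variety. It is a Grassmann bundle over $\tilde Y$. The inverse image of $Z$ is a prime divisor which dominates $\mathrm{Gr}$. Normalisation commutes with smooth base change, so the cover is ramified along this divisor.

Let $Q$ be the function field of $\mathrm{Gr}$. The divisor defines a closed point $\xi$ of the regular curve $\mathcal W_Q$, at which the cover is ramified. It remains ramified at the points of $\mathcal W_{Q^{\mathrm{sep}}}$ above $\xi$. The normalisation of $(\mathcal W_{\bar Q})_{\mathrm{red}}$ maps to $\mathcal W_{Q^{\mathrm{sep}}}$ by a universal homeomorphism. By topological invariance of finite étale covers, the cover is still ramified at its points above $\xi$.

This smooth curve over $\bar Q$, its normalised cover and the points above $\xi$ spread out to smooth families with sections, over a variety dominating $\mathrm{Gr}$. The general fibres are the curves $\tilde D$ with their normalised covers, and the ramification along the sections persists. This proves (3.4.1) and the theorem. $\square$

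If $k$ is finite, $\mathcal U(k)$ may be empty. The conditions of (3.2) can then be met by hypersurfaces of higher degree.

**Theorem (3.5).** *Let $k$ be any perfect field of characteristic $p$, and let $(X,Y)$ and $\mathcal M$ be as in (3.1). There is a smooth geometrically connected curve $C\subset X$, defined over $k$, such that $\langle\mathcal M\rangle\to\langle\mathcal M|_{(C,D)}\rangle$ is an equivalence.*

*In particular, an irreducible convergent (resp. overconvergent) $F$-isocrystal on $X$ remains irreducible on some such curve, as a convergent (resp. overconvergent) $F$-isocrystal.*

*Proof.* For $k$ infinite this is (3.4). Let $k$ be finite. Embed $\tilde Y$ in a projective space, and use the induced embedding of $V$.

Choose $(x_0,\Lambda_0)\in J_0(\bar k)$. For each character $\psi$ of $\Gamma$ ramified along a divisor $Z$ of $\tilde Y_{\bar k}$, choose by (3.4.1) a smooth point $x_\psi$ of $\tilde Y_{\bar k}$ on $Z$, and a linear space $\Lambda_\psi$ transversal to $\tilde Y$ there, such that $\psi$ is ramified on the corresponding arc.

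Each of these choices ranges over a dense open subset of a Grassmann bundle over a base of positive dimension. Over a dense open subset of the base, the excluded locus is a proper subvariety of bounded degree in each fibre. We may therefore take the points $x_i$ above distinct closed points with large residue fields, and each $\Lambda_i$ defined over $k(x_i)$.

By Krasner's lemma, a finite étale cover of $V$ has isomorphic inverse images at sufficiently close points of $V(\bar k((t)))$. So there is $m'\ge m$ such that contact of order $m'$ with all the $(x_i,\Lambda_i)$ ensures (b) and the second part of (c).

We cut $\tilde Y$ successively by $d-1$ hypersurfaces over $k$. We require the $j$-th one to have, at each $x_i$, the same jet of order $m'$ as the $j$-th equation of $\Lambda_i$. We also require it to miss a chosen point on each component of what remains of the singular locus of $\tilde Y$.

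By [P, theo 1.2], a set of hypersurfaces of positive density satisfies these conditions and cuts the smooth locus transversally. By [C-P, §1], a set of density one preserves geometric irreducibility, both of the variety being cut and of its cover with group $\Pi/\operatorname{Fr}(\Pi)$. The final curve thus satisfies (a), (b) and (c). Take for $C$ its intersection with $X$. $\square$

**Remark (3.6).** The Frobenius structure cannot be omitted. Take $k=\bar{\mathbb F}_p$ and $X=\mathbb A^2$. Enumerate the irreducible curves of $X$, with equations $g_1=x,g_2,g_3,\dots$. Let $f_n\in W[x,y]$ be a lift of $g_1\cdots g_n$ without constant term. Choose increasing integers $a_n$ with $p^{a_{n+1}}>p^{a_n}\deg f_n$.

The series $\eta=\sum_n d(f_n^{p^{a_n}})$ converges $p$-adically to a closed form over $W\langle x,y\rangle$. It defines an extension of $\mathbf 1$ by $\mathbf 1$ in the category of convergent isocrystals. Its formal primitive $\sum_n f_n^{p^{a_n}}$ lies in $W[[x,y]]$ and is not a polynomial modulo $p$. So the extension is nontrivial.

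On a lift of any smooth curve of $X$, however, $f_n$ is divisible by $p$ for large $n$. The primitive then converges, and the extension splits. Thus the monodromy group of this isocrystal is $\mathbb G_a$ on $X$, and is trivial on every curve.
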